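\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title[Stable blow-up for wave maps into negatively curved targets]{Stable blow-up without symmetry for wave maps\\ into almost hyperbolic manifolds}
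\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that negative curvature of the target does not imply global regularity of energy-supercritical wave maps, even for generic data. On any complete hyperbolic manifold, for example a closed surface of genus two, we construct metrics arbitrarily $C^\infty$-close to the hyperbolic one with the following property. In every sufficiently large space dimension, there is a nonempty open set of initial data whose wave maps blow up in finite time. No symmetry is imposed on the data.

The singularities are asymptotically \emph{discretely self-similar}. We first prove that a profile whose instabilities grow more slowly than its translation modes produces an open set of singular solutions, once enough space variables are added. We then construct such a profile by changing the metric in a thin annulus, and reduce the required spectral bound to an explicit inequality for Gamma functions. The proof does not use a computer.
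\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem}
A wave map $u:I\times\R^d\to(N,g)$ is a solution of the system which reads, in local coordinates,
\begin{equation}\label{eq:wm}
\Box u^i+\Gamma^i_{jk}(u)\,Q(u^j,u^k)=0,\qquad \Box:=-\partial_t^2+\Delta,\quad Q(f,f'):=-\partial_tf\,\partial_tf'+\nabla f\cdot\nabla f'.
\end{equation}
The system is invariant under Poincar\'e transformations and dilations of $\R^{1+d}$. Its conserved energy is critical for $d=2$ and supercritical for $d\ge3$.

Negative curvature of $N$ is the geometric analogue of a defocusing sign. For $d=2$ it does prevent singularities: global regularity for hyperbolic targets is due to Tao \cite{Ta1}, Sterbenz--Tataru \cite{ST} and Krieger--Schlag \cite{KS}, and \cite{ST} covers all closed targets of negative curvature. For $d\ge3$, Shatah \cite{Sh} found self-similar singularities for maps into spheres. Cazenave--Shatah--Tahvildar-Zadeh \cite{CST} found them for a negatively curved target when $d=7$. Donninger--Glogi\'c \cite{DG} gave explicit examples with negative curvature for $d\ge8$, and proved stability under corotational perturbations for $d=9$. Wei \cite{We} recently reached $d=6$.

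All these solutions lie in a symmetry class, which has infinite codimension among all data. They leave open the possibility that wave maps into a negatively curved manifold are global for a dense set of data. Stability of blow-up outside symmetry was recently proved by Donninger--Moscatelli \cite{DM} for maps into spheres. For defocusing equations, the constructions of Tao \cite{Ta2}, Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} and Shao--Wei--Zhang \cite{SWZ} do not give open sets of data. An open set was obtained in \cite{OA} for a defocusing Schr\"odinger equation in dimension twelve.

Here we prove that generic global regularity fails for negatively curved targets. To our knowledge this is the first open set of singular data for such a target. The target can be a closed surface, with curvature as close to $-1$ as we wish.

\subsection{The main theorem}
Let $(N,h)$ be a complete manifold of dimension $\nu\ge2$ and constant curvature $-1$, and let $p\in N$. We use Poincar\'e ball coordinates centered at $p$ to identify a small geodesic ball $B_\delta(p)$ with a ball in $\R^\nu=\C\times\R^{\nu-2}$. Multiplication by $e^{i\theta}$ acts on the first factor. We prescribe data at $t=-1$, and write
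\[
\K_d:=\{(t,X)\in[-1,0)\times\R^d:\ |X|\le|t|\}.
\]

\begin{theorem}\label{thm:main}
Let $K\ge2$ be an integer and let $\delta>0$ be small. There are a function $\varphi\in C_c^\infty(B_\delta(p))$ with $\|\varphi\|_{C^K}\le\delta$ and integers $n\le d_0$ such that the following holds for the metric $g:=e^{2\varphi}h$.

(i) There is a smooth wave map $u_*:\K_n\to(B_\delta(p),g)$ of the form
\[
u_*(t,x)=|t|^{-i\omega}\,u_*(-1,x/|t|),\qquad\omega>0,
\]
where $u_*(-1,\cdot)$ is radial and not constant.

(ii) For every $d\ge d_0$ there are an integer $s>\frac d2+2$ and a nonempty open set
\[
\mathcal O\subset H^s(\R^d;\R^\nu)\times H^{s-1}(\R^d;\R^\nu)
\]
of data with values in $B_\delta(p)$, such that every wave map $u$ into $(N,g)$ with $(u,\partial_tu)(-1)\in\mathcal O$ breaks down before $t=1$.

(iii) For each such $u$ there are $c,C>0$ and a Poincar\'e transformation $\Lambda$, close to the identity, such that $u\circ\Lambda$ extends to a wave map on $\K_d$ and
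\[
|u\circ\Lambda-u_*|+|t|\,|\partial(u\circ\Lambda-u_*)|\le C|t|^c\qquad\text{on }\K_d.
\]
Here $u_*$ is regarded as a function of $t$ and the first $n$ space variables.
\end{theorem}

\begin{remark}
We comment on the scope of the result.
\begin{enumerate}[(i)]
\item \emph{The target.} The sectional curvatures of $g$ are $-1+O(\delta)$, and $g=h$ outside $B_\delta(p)$. Since $K$ is arbitrary, $h$ is a $C^\infty$ limit of metrics for which generic regularity fails in high dimensions.
\item \emph{The data.} The set $\mathcal O$ contains smooth compactly supported data. Rescaling gives open sets of singular data with arbitrarily small energy. For any probability measure of full support on $H^s\times H^{s-1}$, data in $\mathcal O$ occur with positive probability.
\item \emph{What is not proved.} The theorem does not cover the hyperbolic metric itself, nor low dimensions such as $d=3$. The threshold $d_0$ depends on $K$ and $\delta$, and we do not estimate it. We also do not exclude other singular points, outside the cone $\Lambda(\K_d)$.
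\end{enumerate}
\end{remark}

\subsection{Strategy of the proof and the main ideas}

\subsubsection{Stability from additional variables.}
Suppose that a profile in $\R^{1+n}$ has an unstable mode $\psi$, of size $|t|^{-\lambda}$. Add a space variable $y$. Then $y\psi$ also solves the linearized equation, and it has size $|t|^{1-\lambda}$ in the light cone. If $\re\lambda<1$, it is a decaying perturbation. On the other hand, translating $y\psi$ in $y$ produces an arbitrary multiple of $\psi$. Near the perturbed solution, the instability can therefore be removed by moving the singular point. We use one new variable for each unstable or neutral mode.

The shift of the spectrum caused by additional variables is familiar from anisotropic blow-up for the heat equation; see Merle--Rapha\"el--Szeftel \cite{MRS}. Here it allows us to ignore all modes with $\re\lambda<1$.

\subsubsection{The profile.}
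A radial free wave which is homogeneous of degree $-i\omega$ and regular on the axis has a singular term of order $\frac{n-1}2$ on the light cone. Rotating profiles, and the hypergeometric description of this obstruction, also appear in the work of Cadiot--Ionescu--Palasek \cite{CIP} on the defocusing wave equation. We cancel the singular term by a force of size $\eps^{(n-3)/2}$ acting at distance $\eps$ from the cone. We then choose the metric which exerts this force. Adapting the nonlinearity to the solution is an idea from \cite{CST,DG,Ta2}. The use of high-dimensional focusing to amplify a weak nonlinearity appears in Tao \cite{Ta3}.

\subsubsection{The linear analysis.}
On each spherical harmonic, the linearized operator is close to a rank-one perturbation of the free one. The exponents $\lambda$ then satisfy $\eps^{\lambda-1}Z_\ell(\lambda)\approx1$, with an explicit function $Z_\ell$. We shape the force so that $|Z_\ell|<1$ on the line $\re\lambda=1$, except at the translation modes.

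\subsection{Organization}
Section~\ref{sec:red} derives Theorem~\ref{thm:main} from the existence of a suitable profile (Proposition~\ref{prop:profile}). Section~\ref{sec:free} collects the facts we need about the free equation. The profile and the metric are built in Section~\ref{sec:con}. Section~\ref{sec:spec} contains the spectral bounds and completes the proof.

\section{Self-similar variables and the reduction to profiles}\label{sec:red}

\subsection{The profile equation}
Write the Poincar\'e coordinate as $\eps w$, where $\eps>0$ is small. We consider metrics of the form $e^{2f(|w|^2)}|dw|^2$. With $\kappa:=2f'$, the system \eqref{eq:wm} becomes
\begin{equation}\label{eq:w}
\Box w+\kappa(|w|^2)\Big(Q(|w|^2,w)-\sum_iQ(w^i,w^i)\,w\Big)=0.
\end{equation}
The hyperbolic metric corresponds to $\kappa_0(a):=2\eps^2/(1-\eps^2a)$. For maps with values in $\C\times\{0\}$ the equation is $\Box w+\kappa(|w|^2)\,\ov w\,Q(w,w)=0$, with $Q$ extended bilinearly.

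For $x\in\R^n$ and $\mu\in\C$ we have
\[
\Box\big(|t|^{-\mu}f(x/|t|)\big)=|t|^{-\mu-2}(\Box_\mu f)(x/|t|),\qquad\Box_\mu:=\Delta-(x\cdot\nabla+\mu+1)(x\cdot\nabla+\mu).
\]
We regard radial functions on the unit ball as functions of $\sigma:=1-|x|^2\in[0,1]$. Then
\[
w_*(t,x):=|t|^{-i\omega}\,W(1-|x|^2/t^2)
\]
solves \eqref{eq:w} on $\K_n$ if and only if
\begin{equation}\label{eq:profile}
\begin{gathered}
\Box_{i\omega}W+\kappa(|W|^2)\,\ov W\,\QQ[W]=0,\\
\QQ[W]:=4\sigma(1-\sigma)(W')^2+4i\omega(1-\sigma)WW'+\omega^2W^2.
\end{gathered}
\end{equation}
A \emph{profile} is a nonconstant solution $W\in C^\infty([0,1];\C)$ of \eqref{eq:profile}.

Fix a profile, let $d\ge n$, and write $X=(x,y)\in\R^n\times\R^{d-n}$. Let $B^d$ be the unit ball and $\mathcal X_d^s:=H^s(B^d;\R^\nu)\times H^{s-1}(B^d;\R^\nu)$. For a function $w$ on $\K_d$ and $\tau\ge0$ put
\[
w[\tau](X):=e^{-i\omega\tau}\,(w,\ e^{-\tau}\partial_tw)(-e^{-\tau},e^{-\tau}X),\qquad X\in B^d.
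\]
In these variables \eqref{eq:w} is autonomous, and $U_*:=w_*[0]$ is an equilibrium. The free equation defines a strongly continuous semigroup on $\mathcal X^s_d$, by finite speed of propagation. For integers $s>\frac d2+1$ the nonlinearity is a smooth map into $\mathcal X_d^s$ near $U_*$. By Duhamel's formula, the time-one map $\Phi$ is therefore defined and smooth near $U_*$. Its derivative at $U_*$ is $S(1)$, where $S(\tau)$ is the semigroup of the linearized equation. The generator $\LL_d$ of $S(\tau)$ is a differential operator with smooth coefficients.

\begin{definition}
A \emph{mode of exponent $\lambda\in\C$} is a generalized eigenfunction of the complexification of $\LL_d$, with eigenvalue $\lambda$, which is smooth on the closed ball. The \emph{translation modes} are the linear combinations of $T_j:=(\partial_jw_*)[0]$, $0\le j\le n$, where $\partial_0=\partial_t$. They satisfy $\LL_dT_j=T_j$.

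The profile is \emph{admissible} if every mode of $\LL_n$ with $\re\lambda\ge1$ is a translation mode.
\end{definition}

\subsection{Blow-up from a profile}
Sections~\ref{sec:free}--\ref{sec:spec} prove the following statement.

\begin{proposition}\label{prop:profile}
Given $K$ and $\delta$, there are $n$, $\omega$, $\eps$ and a radial function $\varphi\in C_c^\infty(B_\delta(p))$ with $\|\varphi\|_{C^K}\le\delta$, such that $e^{2\varphi}h$ has an admissible profile $W$ with $\eps W([0,1])\subset B_\delta(p)$.
\end{proposition}

To deduce the theorem we need two lemmas on the linearized flow.

\begin{lemma}\label{lem:split}
For every large integer $s$ there is a splitting $\mathcal X^s_d=E_d\oplus\mathcal X_-^s$ into closed subspaces invariant under $S(\tau)$, such that $S(1)$ has spectral radius less than $1$ on $\mathcal X^s_-$. The space $E_d$ is finite-dimensional, and its complexification is spanned by the modes with $\re\lambda\ge0$.
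\end{lemma}

\begin{proof}
The linearized equation has the form $\Box\psi=A\cdot\partial\psi+A'\psi$, with coefficients smooth on $\K_d$ and $|A|\lesssim|t|^{-1}$. Let
\[
[U]_s^2:=\sum_{|\alpha|=s-1}\big(\|\nabla\partial^\alpha U_0\|_{L^2}^2+\|\partial^\alpha U_1\|_{L^2}^2\big),\qquad U=(U_0,U_1).
\]
Commute the equation with $\partial_X^\alpha$, $|\alpha|=s-1$. Apart from $A\cdot\partial\partial^\alpha\psi$, all the terms on the right contain at most $s-1$ derivatives of $\psi$. The energy inequality on the cone, followed by rescaling, gives
\[
[S(1)U]_s\le e^{C_0+\frac d2-s}[U]_s+C_s\|U\|_{\mathcal X_d^{s-1}},
\]
with $C_0$ independent of $s$. Moreover $S(1)$ is bounded on $\mathcal X_d^{s-1}$, into which $\mathcal X_d^s$ embeds compactly. By Hennion's theorem \cite{He}, these facts imply that the essential spectral radius of $S(1)$ is at most $e^{C_0+d/2-s}$. This is less than $1$ for large $s$.

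Let $E^s$ be the finite-dimensional spectral subspace for the eigenvalues of modulus at least $1$, and $\mathcal X_-^s$ its spectral complement. If $s'>s$, then $E^{s'}\subset E^s$ and $\mathcal X_-^{s'}\subset\mathcal X_-^s$. The projection onto $E^s$ thus maps the dense subspace $\mathcal X_d^{s'}$ onto $E^{s'}$, so that $E^{s'}=E^s$. Hence $E_d:=E^s$ consists of smooth functions. The last assertion follows from the Jordan decomposition of $\LL_d$ on $E_d$.
\end{proof}

For an admissible profile, $E_n$ has a basis $T_0,\dots,T_n,V_1,\dots,V_q$, where each $V_j$ is a real linear combination of modes with $0\le\re\lambda<1$. We regard these as functions on $B^d$ independent of $y$.

\begin{lemma}\label{lem:extra}
If the profile is admissible, then the functions $T_j$, $y_lT_j$ and $V_j$ form a basis of $E_d$. Moreover $y_lV_j\in\mathcal X_-^s$.
\end{lemma}

\begin{proof}
The coefficients of the linearized equation do not depend on $y$, and its first-order terms contain no derivative in $y$. Consequently
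\[
S(\tau)\partial_{y_l}U=e^{\tau}\partial_{y_l}S(\tau)U,\qquad S(\tau)(y_lV)=e^{-\tau}y_lS(\tau)V
\]
for smooth $U$, and for smooth $V$ independent of $y$. The second identity shows that $y_lT_j$ is a mode of exponent $0$. It also shows that $S(\tau)(y_lV_j)$ decays exponentially, so that $y_lV_j\in\mathcal X^s_-$.

Let $U$ be a mode of $\LL_d$ with $\re\lambda\ge0$. By the first identity, $\partial_y^\alpha U$ is either zero or a mode of exponent $\lambda+|\alpha|$. It therefore vanishes for large $|\alpha|$. Choose $\alpha$ of maximal length with $\partial_y^\alpha U\ne0$. Then $\partial_y^\alpha U$ is independent of $y$ and is a mode of $\LL_n$.

If $\alpha=0$, then $U\in E_n\otimes\C$. Otherwise admissibility forces $\lambda=0$ and $|\alpha|=1$, and each $\partial_{y_l}U$ is a translation mode. In this case $U-\sum_ly_l\partial_{y_l}U\in E_n\otimes\C$. So the listed functions span $E_d$, and they are clearly independent.
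\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the profile of Proposition~\ref{prop:profile}. Part (i) holds with $u_*:=\eps w_*$. Put $d_0:=n+q$, let $d\ge d_0$, and fix $s$ as in Lemma~\ref{lem:split}.

We use the strong stable manifold theorem in the following form \cite{HPS,LW}. Let $\Phi$ be a smooth map of a Banach space with a fixed point $U_*$. Suppose that $D\Phi(U_*)$ preserves a splitting $E\oplus\mathcal X_-$, with spectrum in $\{|z|\ge1\}$ on $E$ and spectral radius less than $1$ on $\mathcal X_-$. Then there is a smooth map $\Theta$, from a neighborhood of $0$ in $\mathcal X_-$ to $E$, such that $\|\Theta(V)\|\lesssim\|V\|^2$ and the orbit of $U_*+V+\Theta(V)$ converges exponentially to $U_*$. By Lemma~\ref{lem:split} this applies to our time-one map.

\emph{The open set.} Extend $U_*,V_1,\dots,V_q$ from $B^n$ to smooth compactly supported functions on $\R^n$, keeping the first component of $U_*$ inside the coordinate ball. Let $\eta\in C_c^\infty(\R^{d-n};[0,1])$ equal $1$ for $|y|\le3$. For small $\alpha>0$, let $\mathcal O$ be the open ball of radius $\alpha^2$ in $H^{s'}\times H^{s'-1}(\R^d)$, $s':=s+d+3$, with center
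\[
\eta(y)\Big(U_*+\alpha\sum_{j=1}^qy_jV_j\Big).
\]
The index $s'$ is the one in the statement of the theorem.

Let $w$ be the solution with data in $\mathcal O$, and $w^0$ the solution with data $\eta U_*$. By local well-posedness, both exist on a strip $|t+1|\le t_1\le\frac12$ independent of $\alpha$, and $\|w-w^0\|_{C^{s+2}}\lesssim\alpha$ there. The function $w^0$ is independent of $y$ for $|y|\le\frac52$. All its derivatives agree with those of $w_*$ on $\{t=-1,\ |x|\le1,\ |y|\le2\}$.

\emph{The choice of the singular point.} Let $M_{lj}$ be the infinitesimal Lorentz transformation in the plane of $y_l$ and the $j$-th coordinate, $0\le j\le n$. We normalize it to act as $y_l\partial_j$ on functions independent of $y$. For $a\in\R^{1+n}$, $b=(b_{lj})$ and $e\in\R^q\times\{0\}\subset\R^{d-n}$, let
\[
\Lambda(t,X):=\exp\Big(\sum b_{lj}M_{lj}\Big)(t,X)+(a,e).
\]
Assume that $|(a,b,\alpha e)|\le\alpha$. Taylor's formula in $(a,b)$ gives, in $\mathcal X_d^s$,
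\[
(w\circ\Lambda)[0]-U_*=\Big(\sum a_jT_j+\sum b_{lj}y_lT_j+\sum\alpha e_jV_j\Big)+\alpha\sum y_jV_j+O(\alpha^2).
\]
The error is uniform over $\mathcal O$ and continuous in the parameters. By Lemma~\ref{lem:extra}, the expression in parentheses is $J(a,b,\alpha e)$ for a fixed linear isomorphism $J$ onto $E_d$, and the next term lies in $\mathcal X_-^s$.

Since $\Theta$ vanishes quadratically, $(w\circ\Lambda)[0]$ lies on the stable manifold exactly when an equation of the form
\[
(a,b,\alpha e)=J^{-1}\mathcal E(a,b,e),\qquad\|\mathcal E\|\lesssim\alpha^2,
\]
holds, with $\mathcal E$ continuous. For small $\alpha$, Brouwer's theorem gives a solution, and $|a|+|b|+|e|\lesssim\alpha$.

For this $\Lambda$, the data $(w\circ\Lambda)[0]$ generate a solution $w^\sharp$ on all of $\K_d$, and $w^\sharp[\tau]\to U_*$ exponentially in $\mathcal X_d^s\subset C^1\times C^0$. By uniqueness in light cones, $w^\sharp$ agrees with $w\circ\Lambda$ wherever the latter is defined. This proves (iii). Since $W$ is not constant, $\sup_X|\nabla w^\sharp(t,X)|\gtrsim|t|^{-1}$ as $t\uparrow0$. The wave map therefore cannot remain $C^1$ up to the point $\Lambda(0)$, whose time coordinate is $O(\alpha)$. This proves (ii).
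\end{proof}

\section{The free mode operators}\label{sec:free}

From now on $n$ is a large even integer, and
\[
m:=\frac{n-1}2,\qquad k:=m-\frac12\in\Z,\qquad\omega:=m.
\]

\subsection{Hypergeometric structure}
Let $Y=Y(x/|x|)$ be a spherical harmonic of degree $\ell$, and put $\beta:=m-\mu$. A direct computation gives $\Box_\mu(|x|^\ell F(\sigma)Y)=4|x|^\ell(HF)Y$, where
\[
H:=\sigma(1-\sigma)\partial_\sigma^2+\Big(1-\beta-\big(\mu+\ell+\tfrac32\big)\sigma\Big)\partial_\sigma-\frac{(\mu+\ell)(\mu+\ell+1)}4.
\]
We use this operator only for $(\mu,\ell)=(i\omega,0)$ and for $\frac78\le\re\mu\le\frac{11}8$. In both cases $\re\beta\notin\Z$. With $a:=\frac{\mu+\ell}2$, the equation $HF=0$ has the solutions
\[
F^0:={}_2F_1\big(a,a+\tfrac12;1-\beta;\sigma\big),\qquad F^1:=\sigma^\beta\,{}_2F_1\big(a+\beta,a+\beta+\tfrac12;1+\beta;\sigma\big).
\]
The solution which is regular on the axis is
\[
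F^{\rm ax}:={}_2F_1\big(a,a+\tfrac12;\tfrac n2+\ell;1-\sigma\big)=c_0F^0+c_1F^1.
\]
By the connection and duplication formulas \cite[\S15.10(ii), \S5.5(iii)]{DLMF}, both coefficients are nonzero and
\begin{equation}\label{eq:R}
R_\ell(\mu):=-\frac{c_0}{4\beta c_1}=4^{\beta-1}\frac{\Gamma(\beta)\,\Gamma(\mu+\ell)}{\Gamma(1-\beta)\,\Gamma(2m+\ell-\mu)}.
\end{equation}
Stirling's formula shows that $\beta R_0(\mu)$ is bounded on the strip $\frac78\le\re\mu\le\frac{11}8$. Since $R_{\ell+1}/R_\ell=(\mu+\ell)/(2m+\ell-\mu)$ has modulus at most $1$ there,
\begin{equation}\label{eq:Rbound}
|\beta R_\ell(\mu)|\le C_n\qquad\text{for all }\ell\ge0,\quad\tfrac78\le\re\mu\le\tfrac{11}8.
\end{equation}

Let $\pi(\sigma):=\sigma^{-\beta}(1-\sigma)^{\frac n2+\ell-1}$. The Wronskian of $F^0,F^1$ equals $\beta/(\sigma(1-\sigma)\pi)$. If $S$ vanishes near $0$, the solution of $4H\Omega=-S$ which vanishes near $0$ is therefore
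\begin{equation}\label{eq:voc}
\Omega(\sigma)=\frac1{4\beta}\Big(F^0(\sigma)\int_0^\sigma\pi F^1S-F^1(\sigma)\int_0^\sigma\pi F^0S\Big).
\end{equation}
Let $S\in C_c^\infty((0,1))$. Add to $\Omega$ the multiple of $F^0$ which makes the sum proportional to $F^{\rm ax}$ near $\sigma=1$. This gives a solution $F\in C^\infty([0,1])$ of $4HF=-S$, and
\begin{equation}\label{eq:trace}
F(0)=R_\ell(\mu)\int_0^1\pi F^0S-\frac1{4\beta}\int_0^1\pi F^1S.
\end{equation}

\subsection{Bounds for the inverses}
We write $\|\cdot\|_s$ for the norm of $H^s(B^n)$, where $s$ is real, and $\|f\|_{s,\mu}:=\|f\|_s+|\mu|\,\|f\|_{s-1}$.

\begin{lemma}\label{lem:res}
Let $1\le s<\frac n2$. For $\re\mu\ge\frac n2-s+\frac1{16}$ there are operators $\RR_\mu$, holomorphic in $\mu$ and commuting with rotations, such that
\[
\|\RR_\mu S\|_{s,\mu}\le C_{n,s}\|S\|_{s-1},\qquad\RR_\mu\Box_\mu f=-f\quad\text{for }f\in C^\infty(\ov{B^n}).
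\]
\end{lemma}

\begin{proof}
Consider the free semigroup in the variables $(u,e^{-\tau}\partial_tu)(-e^{-\tau},e^{-\tau}x)$. Extend the data to $\R^n$. The free solution remains bounded in $H^s\times H^{s-1}(\R^n)$ for $-1\le t\le0$. For $0\le r<\frac n2$, Sobolev's inequality and scaling give
\[
\|v(e^{-\tau}\cdot)\|_r\lesssim e^{(\frac n2-r)\tau}\|v\|_{\dot H^r(\R^n)}.
\]
So the semigroup has norm $O(e^{(n/2-s)\tau})$ on $H^s\times H^{s-1}(B^n)$, and the resolvent of its generator $\LL^0$ is uniformly bounded in the stated half-plane.

We have $\LL^0(f,f_1)=(f_1-x\cdot\nabla f,\ \Delta f-x\cdot\nabla f_1-f_1)$. Hence
\[
(\mu-\LL^0)(f,\ \mu f+x\cdot\nabla f)=(0,-\Box_\mu f).
\]
Let $\RR_\mu S$ be the first component of $(\mu-\LL^0)^{-1}(0,S)$. The bound for the second component controls $|\mu|\,\|\RR_\mu S\|_{s-1}$.
\end{proof}

\subsection{Monotonicity of the modulus}
The next lemma will allow us to turn a function of $\sigma$ into a function on the target.

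\begin{lemma}\label{lem:mono}
If $m\ge6$ and $(\mu,\ell)=(im,0)$, then $|F^{\rm ax}|$ is strictly increasing in $\sigma\in[0,1]$.
\end{lemma}

\begin{proof}
Put $\sigma=\cosh^{-2}r$ and $f(r):=\sigma^{\mu/2}F^{\rm ax}(\sigma)$. Then $|f|=|F^{\rm ax}|$ and
\[
f''+2m\coth r\,f'=\mu(\mu-2m)f,\qquad f(0)=1,\quad f'(0)=0.
\]
In particular $(\sinh^{2m}r\,\im(\ov ff'))'=-2m^2\sinh^{2m}r\,|f|^2$. So for $r>0$ we have $f\neq0$ and $\im(f'/f)<0$. Let $\theta:=\coth r-1$ and define $z=z_1+iz_2$ by $f'/f+im=m\theta z$. Then $\theta z_2<1$, and
\[
z'=m\big(-\theta z(z+2)-2(1-i)z+2i\big)+(\theta+2)z.
\]
Since $f'/f=\mu(\mu-2m)r/(2m+1)+O(r^3)$, for small $r>0$ the point $z$ lies in
\[
\mathcal D:=\{z_1<0,\quad z_2>0,\quad|z-i|^2<2\}.
\]
We check that it cannot reach $\partial\mathcal D$. On the circular part of the boundary $|z|^2=1+2z_2$, and
\begin{align*}
\tfrac12\big(|z-i|^2\big)'&=-m\theta(2+z_1+2z_2)-2m(2+z_1)+(\theta+2)(1+z_2)\\
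&\le(\theta+2)\big(2+\sqrt2-m(2-\sqrt2)\big)<0.
\end{align*}
Where $z_2=0$ and $z_1>-1$, we have $z_2'=2m(1+z_1)>0$. Where $z_1=0$ and $z_2>0$, we have $z_1'=mz_2(\theta z_2-2)<0$. Thus $z\in\mathcal D$ for all $r>0$, and $\re(f'/f)=m\theta z_1<0$.
\end{proof}

\section{Construction of the profile and of the metric}\label{sec:con}

In this section $F^0,F^1,F^{\rm ax},c_0,c_1$ and $\beta$ refer to $(\mu,\ell)=(i\omega,0)$. We define
\begin{equation}\label{eq:const}
\begin{gathered}
W_1:=(F^0)'(0)=\frac{\mu(\mu+1)}{4(1-\beta)},\qquad\gamma:=2\re W_1=\frac{m^3}{2((m-1)^2+m^2)}>0,\\
q_0:=\QQ[F^0](0)=\frac{m\mu^2}{1-\beta}\ne0,\qquad c_+:=\frac{q_0}\gamma,\qquad c_-:=\ov{c_+}.
\end{gathered}
\end{equation}

\subsection{The shape of the perturbation}
For a real function $G\in C_c^\infty(\R)$ let $\wh G(z):=\int G(r)e^{zr}\,dr$, and define
\begin{equation}\label{eq:Z}
Z_\ell(\lambda):=\sum_\pm c_\pm\,(m-\mu_\pm)\,R_\ell(\mu_\pm)\,\wh G(\mu_\pm-1),\qquad\mu_\pm:=\lambda\pm i\omega.
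\end{equation}
Note that $Z_\ell(\ov\lambda)=\ov{Z_\ell(\lambda)}$. We fix real $G_1,G_2\in C_c^\infty(\R)$ with $\wh G_1(i\omega)=1$ and $\wh G_2(i\omega)=i$.

The first condition in the next lemma will give a smooth profile. The second will make it admissible.

\begin{lemma}\label{lem:G}
For every large even $n$ there are a real $G\in C_c^\infty(\R)$ and $c>0$ such that
\begin{equation}\label{eq:G1}
q_0R_0(i\omega)\wh G(i\omega)=1
\end{equation}
and, for all $\xi\in\R$,
\begin{equation}\label{eq:G2}
|Z_\ell(1+i\xi)|\le\begin{cases}1-c\min\{\xi^2,1\}&\text{if }\ell\le1,\\1-c&\text{if }\ell\ge2.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Let
\[
\varrho(\xi):=(m-1-i\xi)R_0(1+i\xi),\qquad P_\ell(\xi):=\prod_{j=0}^{\ell-1}\frac{1+j+i\xi}{2m-1+j-i\xi}.
\]
The function $\varrho$ is smooth, bounded and nowhere zero, and $|P_\ell|$ is nonincreasing in $\ell$. We have
\[
Z_\ell(1+i\xi)=\sum_\pm c_\pm\,(\varrho P_\ell)(\xi\pm\omega)\,\wh G(i(\xi\pm\omega)).
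\]
Put $a_1:=1/(q_0R_0(i\omega))$ and $z_0:=c_+\varrho(\omega)a_1$. From \eqref{eq:R} and \eqref{eq:const}, with $\mu=i\omega$,
\[
z_0=\frac{\mu(2m-1-\mu)}{4\gamma(1-\beta)}=\frac{W_1-\mu/2}\gamma,\qquad z_0P_1(\omega)=\frac{W_1}\gamma.
\]
Both numbers have real part $\frac12$. Hence \eqref{eq:G1} implies $Z_0(1)=Z_1(1)=1$.

As $n\to\infty$ we have $W_1/m\to\frac{1+i}8$ and $\gamma/m\to\frac14$, so that
\[
z_0\to\frac{1-3i}2,\qquad P_1(\omega)\to\frac{-1+2i}5,\qquad P_1(3\omega)\to\frac{-9+6i}{13}.
\]
Also $|P_2(\omega)|\to\frac15$ and $|P_2(3\omega)|\to\frac9{13}$. Note that $\frac15+\frac9{26}<0.55$. We may therefore fix $n$ so large that $|z_0|\le1.6$ and each of the numbers
\begin{equation}\label{eq:numbers}
\begin{gathered}
\big|P_\ell(\omega)-\tfrac12P_\ell(3\omega)\big|,\qquad\tfrac12|P_\ell(3\omega)|\qquad(\ell=0,1),\\
2|P_2(\omega)|,\qquad|P_2(\omega)|+\tfrac12|P_2(3\omega)|
\end{gathered}
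\end{equation}
is at most $0.55$.

Define $a_3$ by $c_+\varrho(3\omega)a_3=-\frac12c_-\varrho(\omega)a_1$, and let $a_{-j}:=\ov{a_j}$. Take an even function $\chi_0\in C_c^\infty(\R)$ with $\chi_0\ge0$ and $\int\chi_0=1$, and let $\chi(\xi):=\wh{\chi_0}(i\xi)$. Then $\chi$ is a real Schwartz function, $\chi(0)=1$, $\chi''(0)<0$, and $|\chi|<1$ away from $0$. For large $L$ set
\[
G(r):=L^{-1}\chi_0(r/L)\sum_{j=\pm1,\pm3}a_je^{-ij\omega r}+\theta_1G_1(r)+\theta_2G_2(r),
\]
where the real numbers $\theta_1,\theta_2$ are chosen so that \eqref{eq:G1} holds. They tend to $0$ as $L\to\infty$, and
\[
\wh G(i\xi)=\sum_ja_j\chi(L(\xi-j\omega))+o(1)\qquad\text{uniformly in }\xi.
\]

For $\ell\ge2$ we use $|P_\ell|\le|P_2|$ and the second line of \eqref{eq:numbers}. This gives $|Z_\ell(1+i\xi)|\le0.88+o(1)$, uniformly in $\xi$ and $\ell$.

For $\ell\le1$ we obtain, uniformly in $\xi$,
\[
Z_\ell(1+i\xi)=\sum_{j=-2}^2Z_{\ell,j}\,\chi(L(\xi-2j\omega))+o(1),
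\]
where
\[
Z_{\ell,0}=1,\qquad|Z_{\ell,\pm1}|=|z_0|\,\big|P_\ell(\omega)-\tfrac12P_\ell(3\omega)\big|,\qquad|Z_{\ell,\pm2}|=\tfrac12|z_0|\,|P_\ell(3\omega)|.
\]
The last two numbers are at most $0.88$. So for each $r_0>0$ and all large $L$, the supremum of $|Z_\ell(1+i\xi)|$ over $|\xi|\ge r_0/L$ is less than $1$.

Finally, $r\mapsto|Z_\ell(1+ir/L)|^2$ is even, equals $1$ at $r=0$, and converges to $\chi^2$ in $C^2([-1,1])$. For large $L$ it is thus uniformly concave on a fixed interval $[-r_0,r_0]$. Fixing $L$ large proves \eqref{eq:G2}.
\end{proof}

We now fix $n$ and $G$, with $m>2K$ and $m\ge6$. All constants below may depend on them. The parameter $\eps$ tends to $0$ along the sequence on which $\eps^{i\omega}=1$.

\subsection{The profile}
For $\zeta\in\C$ with $|\zeta|\le1$ let
\begin{equation}\label{eq:b}
G_\zeta:=G+(\re\zeta)G_1+(\im\zeta)G_2,\qquad b(\sigma):=\sigma^{m-1}G_\zeta\big(\log(\sigma/\eps)\big).
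\end{equation}
The function $b$ is real, it is supported where $\sigma\approx\eps$, and $|b^{(j)}|\lesssim\eps^{m-1-j}$.

\begin{lemma}\label{lem:W}
For small $\eps$ there are $\zeta=O(\eps)$ and a solution $W\in C^\infty([0,1])$ of
\begin{equation}\label{eq:Wb}
4HW+\big(\kappa_0(|W|^2)+b\big)\ov W\QQ[W]=0
\end{equation}
such that $W(0)=1$ and $W'(0)=W_1+O(\eps^2)$. Moreover
\begin{equation}\label{eq:Wbounds}
\|W\|_{C^k}\lesssim1,\qquad\|W\|_{C^{k+1}}\lesssim\eps^{-1/2},
\end{equation}
and $W\to F^{\rm ax}/c_0$ locally uniformly on $(0,1]$ as $\eps\to0$.
\end{lemma}

\begin{proof}
\emph{Local solutions with $b=0$.} Let $\mathcal A$ be the Banach algebra of power series $\sum S_j\sigma^j$ with $\sum|S_j|(3/4)^j<\infty$. Conjugation acts on the coefficients. The equation $HF=S$ reads
\[
(j+1)(j+1-\beta)F_{j+1}-\big(j+\tfrac\mu2\big)\big(j+\tfrac{\mu+1}2\big)F_j=S_j.
\]
The first coefficient never vanishes, and the ratio of the two coefficients tends to $1$. Hence $H$ has a bounded right inverse from $\mathcal A$ to $\{F:F(0)=0,\ F''\in\mathcal A\}$. Since $\kappa_0=O(\eps^2)$, the contraction principle gives an analytic solution $W^0=F^0+O(\eps^2)$ of \eqref{eq:Wb} with $b=0$, on $|\sigma|<\frac34$, with $W^0(0)=1$.

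The same argument applies to series in $1-\sigma$, with $(j+1)(j+\frac n2)$ as the first coefficient. For $|A-1/c_0|\le1$ it gives analytic solutions $W^A=AF^{\rm ax}+O(\eps^2)$ on $|1-\sigma|<\frac34$, depending continuously on $A$.

\emph{The effect of $b$.} Let $W=W^0+\Omega$ solve \eqref{eq:Wb}, with $\Omega=0$ to the left of the support of $b$. Assume that
\begin{equation}\label{eq:boot}
|\Omega|+\sigma|\Omega'|\le C_1\sigma^m
\end{equation}
on an interval $[0,\sigma_1]\subset[0,\frac12]$. Then $4H\Omega=-S$ there, where $S$ vanishes for $\sigma\ll\eps$ and
\[
S=\big(q_0+O(\eps)\big)b+O(\eps^2\sigma^{m-1}).
\]
The constants in these errors may depend on $C_1$. For small $\eps$, however, $\int\sigma^{-m}|S|$ is bounded independently of $C_1$. Thus \eqref{eq:voc} improves \eqref{eq:boot} if $C_1$ is large. By continuity, $W$ exists on $[0,\frac12]$ and satisfies \eqref{eq:boot}. Applying powers of $\sigma\partial_\sigma$ to the equation for $\Omega$ gives, by induction, $|\Omega^{(j)}|\lesssim\sigma^{m-j}$ for every $j$. This implies \eqref{eq:Wbounds} on $[0,\frac12]$.

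Since $\eps^{i\omega}=1$, we have $\int\sigma^{-\beta}b=\wh G(i\omega)+\zeta$. By \eqref{eq:voc}, \eqref{eq:R} and \eqref{eq:G1},
\[
W=F^0+\Big(\frac{c_1}{c_0}-\frac{q_0\zeta}{4\beta}\Big)F^1+O(\eps)
\]
in $C^1$ on compact subsets of $(0,\frac12]$.

\emph{Matching.} The Cauchy data of $W$ and $W^A$ agree at $\sigma=\frac12$ if and only if
\[
Ac_0=1+O(\eps),\qquad Ac_1=\frac{c_1}{c_0}-\frac{q_0\zeta}{4\beta}+O(\eps),
\]
where the errors are certain continuous functions of $(A,\zeta)$. Brouwer's theorem gives a solution with $A=1/c_0+O(\eps)$ and $\zeta=O(\eps)$.
\end{proof}

\subsection{The metric}\label{sec:metric}
By Lemma~\ref{lem:W}, there is $\sigma_0>0$, independent of $\eps$, such that $(|W|^2)'\ge\gamma/2$ on $[0,\sigma_0]$. By Lemma~\ref{lem:mono}, $|W|^2\ge1+c$ on $[\sigma_0,1]$ for small $\eps$, with $c>0$ independent of $\eps$. The values of $|W|^2$ on the support of $b$ are $1+O(\eps)$. Each of them is therefore attained exactly once on $[0,1]$.

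It follows that there is $\kappa_1\in C_c^\infty((1,1+C\eps))$ with
\[
\kappa_1(|W(\sigma)|^2)=b(\sigma)\quad\text{on }[0,1],\qquad|\kappa_1^{(j)}|\lesssim\eps^{m-1-j}\quad(0\le j\le k).
\]
In the Poincar\'e coordinate $z=\eps w$ we set
\begin{equation}\label{eq:phi}
\varphi(z):=-\frac12\int_{|z|^2/\eps^2}^\infty\kappa_1(a)\,da.
\end{equation}
This function is smooth and supported in $|z|\le2\eps$, and $\|\varphi\|_{C^K}\lesssim\eps^{m-2K}$. The metric $e^{2\varphi}h$ has $\kappa=\kappa_0+\kappa_1$. By \eqref{eq:Wb}, $W$ is a profile for this metric.

\section{The spectral bounds}\label{sec:spec}

\subsection{The linearized operator}
The linearization of \eqref{eq:w} at $w_*$ splits into two parts. The component $\psi$ in $\C$ satisfies
\begin{equation}\label{eq:lin}
\Box\psi+\kappa\big(2\ov w_*Q(w_*,\psi)+Q(w_*,w_*)\ov\psi\big)+\kappa'\,\ov w_*Q(w_*,w_*)\big(\ov w_*\psi+w_*\ov\psi\big)=0,
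\end{equation}
where $\kappa$ and $\kappa'$ are evaluated at $|w_*|^2$. Each component in $\R^{\nu-2}$ satisfies
\begin{equation}\label{eq:normal}
\Box\psi+\kappa\big(Q(|w_*|^2,\psi)-Q(w_*,\ov w_*)\psi\big)=0.
\end{equation}

To complexify \eqref{eq:lin} we treat $\psi$ and $\ov\psi$ as independent unknowns. An eigenfunction with eigenvalue $\lambda$ then corresponds to a pair of solutions $|t|^{-\mu_\pm}f_\pm(x/|t|)$, with $\mu_\pm=\lambda\pm i\omega$. The equation for $f=(f_+,f_-)$ is
\begin{equation}\label{eq:pencil}
\Box_{\mu_\pm}f_\pm+(\V f)_\pm=0,
\end{equation}
where $\V=\V(\lambda)$ is a first-order operator, affine in $\lambda$, which commutes with rotations. Write $f^\flat(x):=f(x/|x|)$, and split
\[
\V=\V_1+\V_2,\qquad(\V_1f)_\pm:=c_\pm\,b'(\sigma)\,(f_+^\flat+f_-^\flat).
\]
For $\re\lambda\ge\frac78$ the norms $\|\cdot\|_{s,\mu_\pm}$ and $\|\cdot\|_{s,\lambda}$ are uniformly equivalent.

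\begin{lemma}\label{lem:V}
If $|s-k|\le\frac18$ and $\re\lambda\ge\frac78$, then
\[
\|\V_1f\|_{s-1}\lesssim\eps^{k-s}\|f\|_{s},\qquad\|\V_2f\|_{s-1}\lesssim\eps^{k+1-s}\|f\|_{s,\lambda}.
\]
The lower-order terms in \eqref{eq:normal} satisfy the same bound as $\V_2$. If $Y$ is a normalized spherical harmonic of degree $\ell$, then $\|b'Y\|_{s-1}\lesssim\eps^{k-s}(1+\ell)^{s-1}$.
\end{lemma}

\begin{proof}
In this proof the norms of $v$ are taken on $\{\frac12<|x|<1\}$. On the shell $\Sigma:=\{\sigma\le C\eps\}$ we have $\|v\|_{L^2(\Sigma)}\lesssim\eps^{1/2}\|v\|_{H^1}$. If $v$ vanishes on the unit sphere, then $\|v\|_{L^2(\Sigma)}\lesssim\eps^{3/2}\|v\|_{H^2}$.

Call $a$ a \emph{shell function} if it is supported in $\Sigma$ and $|\partial^ja|\lesssim\eps^{-j}$ for $j\le k$. By the trace theorem, $\|v^\flat\|_{H^r}\lesssim\|v\|_{H^{r+1}}$. The Leibniz rule now gives
\begin{equation}\label{eq:mult}
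\|av\|_r\lesssim\eps^{\frac12-r}\|v\|_{H^r},\qquad\|a(v-v^\flat)\|_r\lesssim\eps^{\frac32-r}\|v\|_{H^{r+1}}
\end{equation}
for integers $2\le r\le k$. By interpolation these bounds hold for real $r$ in the same range. We take $r=s-1$. Since $\eps^{2-m}b'$ is a shell function, the first bound gives the claims for $\V_1$ and $b'Y$.

Along the profile we have $\kappa=\kappa_0+b$ and $\kappa'=\kappa_0'+b'/(|W|^2)'$. Thus $\V_2f$ consists of terms of three kinds.
\begin{enumerate}[(a)]
\item The terms containing $\kappa_0$ or $\kappa_0'$. They multiply $f$, $\lambda f$ or $\nabla f$ by functions whose $C^k$ norm is $O(\eps^{3/2})$, by \eqref{eq:Wbounds}.
\item The terms containing $b$, and the terms in which $b'$ is multiplied by
\[
\frac{\ov W^2\QQ[W]}{(|W|^2)'}-c_+,\qquad\frac{|W|^2\QQ[W]}{(|W|^2)'}-c_+,
\]
or by their conjugates. These differences are $O(\eps)$ on $\Sigma$, by Lemma~\ref{lem:W}. So all these terms multiply $f$, $\lambda f$ or $\nabla f$ by $\eps^{m-1}$ times a shell function.
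\item The terms $c_\pm b'(f_++f_--f_+^\flat-f_-^\flat)$.
\end{enumerate}
The terms in (a) are smaller than required. For (b) and (c), the two bounds in \eqref{eq:mult} give the factor $\eps^{m+\frac12-s}=\eps^{k+1-s}$. Equation \eqref{eq:normal} does not contain $\kappa'$, so it has only terms of the kinds (a) and (b).
\end{proof}

Let $\RR:=\operatorname{diag}(\RR_{\mu_+},\RR_{\mu_-})$. By Lemma~\ref{lem:res}, a smooth solution of \eqref{eq:pencil} satisfies
\begin{equation}\label{eq:BS}
f=\RR\V f.
\end{equation}
Recall that $\frac n2=k+1$. For $s=k-\frac18$ and $\re\lambda\ge\frac54$, Lemmas~\ref{lem:res} and~\ref{lem:V} show that $\RR\V$ has norm $O(\eps^{1/8})$. So \eqref{eq:lin} has no modes with $\re\lambda\ge\frac54$. In the same way, with $s=k+\frac18$, \eqref{eq:normal} has no modes with $\re\lambda\ge1$.

\subsection{Reduction to a scalar equation}
From now on
\[
s=k+\tfrac18,\qquad\tfrac{15}{16}\le\re\lambda\le\tfrac54.
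\]
Then $\RR\V_2$ has norm $O(\eps^{7/8})$ with respect to $\|\cdot\|_{s,\lambda}$.

All our operators commute with rotations. We may therefore restrict them to products of radial functions with a fixed normalized spherical harmonic $Y$, of degree $\ell$. For such $f$, define the number $\tr f$ by $f_++f_-=(\tr f)Y$ on the unit sphere. Then
\[
\V_1f=(\tr f)\,\mathcal B,\qquad\mathcal B:=(c_+,c_-)\,b'(\sigma)Y.
\]
Equation \eqref{eq:BS} becomes
\begin{equation}\label{eq:rankone}
f=(\tr f)\,(1-\RR\V_2)^{-1}\RR\mathcal B.
\end{equation}
Its solutions form a space of dimension at most one. A nonzero solution has $\tr f\neq0$, and it can exist only if $D_\ell(\lambda)=1$, where
\[
D_\ell(\lambda):=\tr\big((1-\RR\V_2)^{-1}\RR\mathcal B\big).
\]
This function is holomorphic in $\lambda$.

\begin{lemma}\label{lem:D}
Let $\Xi:=|\lambda|+\ell$. If $\Xi\ge\eps^{-1/3}$, then $|D_\ell(\lambda)|\lesssim\eps^{1/24}$. If $\Xi\le\eps^{-1/3}$, then
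\[
D_\ell(\lambda)=\eps^{\lambda-1}Z_\ell(\lambda)+O(\eps^{1/4}).
\]
\end{lemma}

\begin{proof}
The trace theorem and interpolation give
\[
(1+\ell)^{s-\frac12}|\tr f|\lesssim\|f\|_s,\qquad(1+\ell)^{s-1}|\tr f|\lesssim\|f\|_{s-\frac12}\lesssim|\lambda|^{-\frac12}\|f\|_{s,\lambda}.
\]
Hence $|\tr f|\lesssim(1+\ell)^{1-s}\,\Xi^{-1/2}\|f\|_{s,\lambda}$. By Lemma~\ref{lem:V}, $\|\mathcal B\|_{s-1}\lesssim\eps^{-1/8}(1+\ell)^{s-1}$. It follows that
\[
|D_\ell(\lambda)|\lesssim\eps^{-1/8}\,\Xi^{-1/2},\qquad|D_\ell(\lambda)-\tr\RR\mathcal B|\lesssim\eps^{3/4}.
\]
This proves the first claim.

Let $\Xi\le\eps^{-1/3}$, $\mu=\mu_\pm$ and $\beta=m-\mu$. By Lemma~\ref{lem:res}, $\RR_\mu(b'Y)=|x|^\ell F(\sigma)Y$, where $F$ is the smooth solution of $4HF=-(1-\sigma)^{-\ell/2}b'$. We compute $F(0)$ from \eqref{eq:trace}.

The distance from $\re\beta$ to $\Z$ is at least $\frac14$. So the ratio of consecutive terms in the series for $F^0$ and $\sigma^{-\beta}F^1$ is $O(\Xi^2\sigma)$. On the support of $b$, each of the functions
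\[
F^0,\qquad\sigma^{-\beta}F^1,\qquad(1-\sigma)^{\frac{n+\ell}2-1}
\]
is therefore $1+O(\eps^{1/3})$. Also $\int|\sigma^{-\beta}b'|\lesssim\eps^{\re\lambda-1}\le\eps^{-1/16}$ and $\int|b'|\lesssim\eps^{m-1}$. Using \eqref{eq:Rbound}, we obtain
\[
F(0)=R_\ell(\mu)\int\sigma^{-\beta}b'\,d\sigma+O(\eps^{1/4}).
\]
Integration by parts and \eqref{eq:b} give
\[
\int\sigma^{-\beta}b'\,d\sigma=\beta\,\eps^{\mu-1}\,\wh{G_\zeta}(\mu-1).
\]
Finally $\eps^{\mu-1}=\eps^{\lambda-1}$ and $\wh{G_\zeta}(\mu-1)=\wh G(\mu-1)+O(\eps)$. We multiply by $c_\pm$, sum over the two signs, and compare with \eqref{eq:Z}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:profile}}
Take $W$ from Lemma~\ref{lem:W} and $\varphi$ from \eqref{eq:phi}. Since $m>2K$, for small $\eps$ we have $\|\varphi\|_{C^K}\le\delta$. The support of $\varphi$ and the range of $\eps W$ lie in $B_\delta(p)$. It remains to prove that $W$ is admissible. We have already excluded modes of \eqref{eq:normal} with $\re\lambda\ge1$, and modes of \eqref{eq:lin} with $\re\lambda\ge\frac54$.

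\emph{Location of the exponents.} Suppose that $D_\ell(\lambda)=1$, where $\lambda=1+\vartheta+i\xi$ and $0\le\vartheta\le\frac14$. By Lemma~\ref{lem:D}, $|\lambda|+\ell\le\eps^{-1/3}$. By \eqref{eq:Rbound} and Cauchy's estimates, $Z_\ell'$ is bounded on our strip, uniformly in $\ell$. With $M:=\log(1/\eps)$, Lemma~\ref{lem:D} gives
\[
1-C\eps^{1/4}\le e^{-M\vartheta}\big(|Z_\ell(1+i\xi)|+C\vartheta\big).
\]
By \eqref{eq:G2}, the right-hand side is at most $e^{-M\vartheta/2}$ for small $\eps$. Hence $\vartheta\lesssim\eps^{1/4}$, and then $|Z_\ell(1+i\xi)|\ge1-C\eps^{1/4}$. Using \eqref{eq:G2} again, we conclude that
\[
\ell\le1,\qquad|\lambda-1|\lesssim\eps^{1/8}.
\]

For $\ell\le1$ we have $Z_\ell(1)=1$. Therefore
\[
D_\ell(1+z/M)-1=e^{-z}-1+O(1/M)\qquad\text{for }|z|\le1.
\]
By Rouch\'e's theorem, $D_\ell-1$ has exactly one zero in $|\lambda-1|\le1/M$, and this zero is simple. The translation modes are nonzero eigenfunctions with $\lambda=1$, one for each spherical harmonic of degree $0$ or $1$. So the zero is $\lambda=1$. Since $\eps^{1/8}\ll1/M$, there is no other eigenvalue with $\re\lambda\ge1$. By \eqref{eq:rankone}, the eigenfunctions for $\lambda=1$ are exactly the translation modes.

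\emph{Absence of Jordan chains.} Suppose that $(\LL_n-1)U^1=U^0$, where $U^1$ is smooth and $U^0\ne0$ is an eigenfunction. After projecting, we may assume that both belong to a single spherical harmonic, of degree $\ell\le1$. The function $U(\lambda):=U^0+(\lambda-1)U^1$ satisfies
\[
(\lambda-\LL_n)U(\lambda)=(\lambda-1)^2U^1.
\]
Its first component $f(\lambda)$ thus solves \eqref{eq:pencil}, and hence \eqref{eq:rankone}, up to an error $O(|\lambda-1|^2)$. Applying $\tr$ gives
\[
\big(1-D_\ell(\lambda)\big)\tr f(\lambda)=O(|\lambda-1|^2).
\]
This is impossible, since $\tr f(1)\ne0$ and the zero of $1-D_\ell$ is simple.

Every mode with $\re\lambda\ge1$ is therefore a translation mode, and $W$ is admissible.\qed

\end{document}
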